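\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,booktabs,enumerate}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Frob}{Frob}

\newcommand{\A}{{\mathbf A}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\Gm}{{\mathbf G}_m}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\simc}{\mathrm{sc}}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
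\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\title[Classical groups ramified at one prime]{Symplectic and orthogonal Galois groups of arbitrary rank ramified at a single prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split group of type $B_n$, $C_n$ or $D_{2n}$. We show that, for all primes $p$ in a set of density one, there is a Galois number field unramified outside $p$ and $\infty$ whose Galois group contains a finite simple group of type $G$ and characteristic $p$ with index at most $2$. When $m\ge 7$ and $m\equiv 0,\pm1 \bmod 8$, we realise the group $\Spin_m(\F_q)$ itself, hence also its simple quotient. For a positive proportion of primes, one can take $q=p$. The fields come from compatible systems of conductor one, whose $p$-adic images we determine exactly.
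\end{abstract}

\maketitle

\section{\bf Introduction}

Let $p$ be a prime. The problem of describing the Galois groups of number fields unramified outside $p$ and $\infty$ was studied by Harbater~\cite{har94}, by analogy with covers of the affine line in characteristic $p$. Modular forms of level one provide groups containing $\SL_2(\F_p)$ for $p\ge 11$ (see~\cite{ser73}). Gross~\cite{gro98} proposed using automorphic forms on larger groups to obtain other groups of Lie type in characteristic $p$. This leads to the following question: given a Dynkin type, does it occur for all large $p$? In this note, we show that each of the types $B_n$, $C_n$ and $D_{2n}$ occurs for {\it almost all} $p$, that is, for a set of primes of Dirichlet density one. All our symplectic, orthogonal and spin groups are split.

\begin{thmA}
Let $m\ge 7$ be an integer with $m\equiv 0,\pm 1\bmod 8$. For almost all primes $p$, there are a power $q$ of $p$ and a Galois number field $N/\Q$, unramified outside $p$ and $\infty$, such that $\Gal(N/\Q)\simeq \Spin_m(\F_q)$. In particular, the same holds for the simple group $\Omega_m(q)$ if $m$ is odd, and $\mathrm{P}\Omega_m^+(q)$ if $m$ is even. For a set of primes of positive density, we can take $q=p$.
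\end{thmA}

This is a consequence of a more precise result. Let $\CG$ be either $\GSp_{2n}$ with $n\ge1$, or $\GSpin_m$ with $m\ge7$ and $m\not\equiv 2\bmod 4$. Let $\nu:\CG\to\Gm$ be the similitude character. Its kernel $\CG^{\der}$ is $\Sp_{2n}$ or $\Spin_m$. We set $a=0$ if $\CG=\GSpin_m$ with $m\equiv0,\pm1\bmod 8$, and $a=1$ otherwise.

\begin{thmB}
For almost all primes $p$, there are a finite unramified extension $K/\Q_p$ and a continuous homomorphism $\rho:\Gal(\Qbar/\Q)\to\CG(\CO_K)$, unramified outside $p$ and $\infty$ and crystalline at $p$, whose image is
$$\CG^{\der}(\CO_K)\ \text{ if } a=0,\qquad \{g\in\CG(\CO_K):\nu(g)\in\Z_p^\times\}\ \text{ if } a=1.$$
For a set of primes of positive density, we can take $K=\Q_p$.
\end{thmB}

For example, for every $n$ and almost all $p$, there is a power $q$ of $p$ such that one of $\PSp_{2n}(\F_q)$ and $\PGSp_{2n}(\F_q)$ is the Galois group of a number field unramified outside $p$ and $\infty$. We can also obtain any fixed number of independent such fields.

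\begin{thmC}
Let $\CG_1,\ldots,\CG_t$ be groups as above, not necessarily distinct. For almost all primes $p$, the homomorphisms $\rho_i:\Gal(\Qbar/\Q)\to\CG_i(\CO_{K_i})$ of Theorem~B can be chosen so that the image of $(\rho_1,\ldots,\rho_t)$ contains $\prod_i\CG_i^{\der}(\CO_{K_i})$.
\end{thmC}

These theorems fall short of a complete answer to the question above. We do not prove that the exceptional set of primes is finite. We also say nothing about the other Dynkin types.

The earlier results known to us with a single ramified prime concern groups of small rank. For $p\le 7$, non-solvable fields were obtained from Hilbert and Siegel modular forms by Demb\'el\'e~\cite{dem09}, Demb\'el\'e--Greenberg--Voight~\cite{dgv11} and Dieulefait~\cite{die12}. For large $p$, the closest results are the large image theorems for $\GSp_4$ of Dieulefait~\cite{die02} and Weiss~\cite{wei22}. In arbitrary rank, symplectic and odd orthogonal groups were realised over $\Q$ by Khare--Larsen--Savin~\cite{kls08,kls10} (see also~\cite{adsw15}). There, the image is forced to be large by a supercuspidal component at an auxiliary prime, and that prime ramifies in the resulting field.

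We use the weight in place of an auxiliary prime. A count shows that there are self-dual cusp forms of level one on $\GL_m$ whose weights avoid any given finite set of hyperplanes. For such weights, potential automorphy shows that the monodromy group is as large as possible for almost all $p$, and a theorem of Larsen~\cite{lar95} then shows that the image is large. The exact image is determined by using the fact that $\Q$ has no unramified extension.

Several of these ideas have appeared before. The counting of level one forms by induction on endoscopic groups, and the restrictions that level one places on their Sato--Tate groups, are in Chenevier--Renard~\cite{cr15} and Ta\"ibi~\cite{tai17}. Our irreducibility argument is a variant of those in~\cite[\S5.5]{blggt} and~\cite{xia19}. Lifts of conductor one to $\GSpin$ also appear in~\cite{tai25}. We rely on Arthur's classification~\cite{art13}, and so on the stabilisation of the twisted trace formula on which it rests.

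The note is organised in the following way. In Section~\ref{sec:weights}, we define generic weights. In Section~\ref{sec:forms}, we prove that cusp forms of level one and generic weight exist. In Section~\ref{sec:systems}, we compute the monodromy groups of their Galois representations. In Section~\ref{sec:fields}, we determine the images and prove the three theorems.

\section{\bf Background on classical groups and weights}\label{sec:weights}

\subsection{Weights}
We let $G\subset\SL_m$ be one of the groups of rank $n$ in the following table. We write $d(G)$ for its number of positive roots, and $G^\vee$ for the split group over $\Z$ whose dual group is $G$.

\begin{center}
\begin{tabular}{@{}ccccc@{}}\toprule
$G$ & $G^\vee$ & $\delta$ & $\epsilon$ & $\CG$\\\midrule
$\Sp_{2n}$ & $\SO_{2n+1}$ & $(n-\frac12,\ldots,\frac12)$ & $\frac12$ & $\GSp_{2n}$\\
$\SO_{2n+1}$ & $\Sp_{2n}$ & $(n,\ldots,1)$ & $0$ & $\GSpin_{2n+1}$\\
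$\SO_{2n}$, $n$ even & $\SO_{2n}$ & $(n-1,\ldots,0)$ & $0$ & $\GSpin_{2n}$\\\bottomrule
\end{tabular}
\end{center}

\medskip
A {\it weight} for $G$ is a vector $w=(w_1,\ldots,w_n)\in\delta+\Z^n$ such that $w_i-w_{i+1}\ge2$ for $i<n$, and $w_n\ge2$. Then $w-\delta$ is a regular dominant weight of $G^\vee$, and we let $V_w$ be the irreducible representation with that highest weight. We say that $w$ is {\it even} if the coordinates of $w-\delta$ have even sum. In that case, the centre of $G^\vee$ acts trivially on $V_w$.

We let $W(w)$ be the set $\{\pm w_1,\ldots,\pm w_n\}$, with $0$ added when $m$ is odd. It has $m$ elements, any two of which differ by at least $2$.

\subsection{Generic weights}
We say that a weight $w$ is {\it generic} if the following hold:
\begin{enumerate}[(G1)]
\item $\sum_i e_iw_i\neq0$ for every non-zero $e\in\{0,\pm1\}^n$;
\item no semisimple subalgebra of $\mathfrak{sl}_m$ of rank less than $n$, over an algebraically closed field of characteristic $0$, contains an element whose set of eigenvalues is $W(w)$.
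\end{enumerate}

\begin{lem}\label{lem:generic}
There is a vector $u\in(2\Z)^n$, with $u_1>\cdots>u_n>0$, such that $\delta+ku$ is an even generic weight for all large integers $k$.
\end{lem}

\begin{proof}
Up to isomorphism, there are finitely many semisimple Lie algebras of rank less than $n$, and each has finitely many representations of dimension $m$. For each such representation, the ordered $m$-tuples of eigenvalues lie in a finite union of rational linear subspaces of dimension less than $n$. So the weights which fail (G1) or (G2) lie in a finite union of linear hyperplanes of $\Q^n$. We choose $u$ outside these hyperplanes. The line $\delta+\Q u$ then meets each of them only once.
\end{proof}

\begin{lem}\label{lem:diagram}
Assume that $G^{\ad}$ is simple, and let $w$ be generic. Then $w$, viewed as a dominant cocharacter of $G^{\ad}$, is not fixed by any non-trivial automorphism of the Dynkin diagram.
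\end{lem}

\begin{proof}
Only type $D_n$ needs to be considered. The last two simple roots take the distinct values $w_{n-1}\pm w_n$ on $w$. When $n=4$, the remaining extremal root takes the value $w_1-w_2$, which differs from both by (G1).
\end{proof}

\section{\bf Automorphic representations of level one}\label{sec:forms}

An automorphic representation has {\it level one} if it is unramified at every finite place. Let $w$ be a weight for $G$. We let $\Pi_G(w)$ be the set of self-dual cuspidal automorphic representations of $\GL_m(\A_\Q)$ of level one whose infinitesimal character is $W(w)$. We let $N_G(w)$ be the number, with multiplicity, of discrete automorphic representations of $G^\vee$ of level one whose archimedean component is a discrete series with infinitesimal character $w$.

\subsection{The trace formula}

\begin{thm}[Arthur]\label{thm:trace}
We have $N_G(w)=O(w_1^{d(G)})$. Moreover, there is a constant $c_G>0$ such that, for even weights $w$,
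$$N_G(w)=c_G\dim V_w+O(w_1^{d(G)-1}).$$
The implied constants depend only on $G$.
\end{thm}

\begin{proof}
Since $V_w$ has regular highest weight, $N_G(w)$ is given by the formula in~\cite[Theorem 6.1 and Corollary 6.2]{art89}, which is made explicit for our groups in~\cite[\S3]{tai17}. It is a finite sum indexed by pairs consisting of a Levi subgroup and a conjugacy class in it, and the index set does not depend on $w$. The central elements of $G^\vee$ contribute a fixed positive multiple of the sum of their traces on $V_w$. By the degenerate Weyl character formula (see~\cite[\S1]{cc09}), every other term is $O(w_1^{d'})$, where $d'<d(G)$ is the number of positive roots of the corresponding centraliser.
\end{proof}

\subsection{Endoscopic classification}
We need the following part of~\cite[Theorems 1.4.1, 1.4.2 and 1.5.2]{art13}. For its formulation in level one, see~\cite[Chap.~3]{cr15} and~\cite[\S4]{tai17}.

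\begin{thm}[Arthur]\label{thm:classification}
Let $w$ be a weight for $G$.
\begin{enumerate}[(i)]
\item Each representation counted by $N_G(w)$ has a parameter $\pi_1[b_1]\boxplus\cdots\boxplus\pi_s[b_s]$, where the $\pi_i$ are self-dual cuspidal representations of general linear groups of level one. The set $W(w)$ is obtained by replacing each eigenvalue $x$ of the infinitesimal character of each $\pi_i$ with $x+\frac{b_i-1}{2},x+\frac{b_i-3}{2},\ldots,x-\frac{b_i-1}{2}$.
\item A parameter in which all $b_i=1$ contributes at most $C_G$ to $N_G(w)$, where $C_G$ depends only on $G$.
\item Each element of $\Pi_G(w)$ is the parameter of a representation counted by $N_G(w)$. In particular, $\#\Pi_G(w)\le N_G(w)$.
\end{enumerate}
\end{thm}

\subsection{Existence of forms of generic weight}

\begin{prop}\label{prop:existence}
There are infinitely many even generic weights $w$ such that $\Pi_G(w)$ is non-empty.
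\end{prop}

\begin{proof}
Let $w=\delta+ku$ be as in Lemma~\ref{lem:generic}, and $d=d(G)$. By the Weyl dimension formula and Theorem~\ref{thm:trace}, there is a constant $c>0$ such that $N_G(w)\ge ck^d$ for large $k$.

Consider a parameter which contributes to $N_G(w)$. No two elements of $W(w)$ differ by $1$, so all $b_i=1$. The infinitesimal characters of the $\pi_i$ therefore partition $W(w)$ into subsets $W_i$ with $W_i=-W_i$.

Suppose that $G$ is orthogonal and $\#W_i=2n_i$. By Clozel's purity lemma~\cite[Lemme 4.9]{clo90}, the archimedean parameter of $\pi_i$ is a sum of $n_i$ irreducible orthogonal representations of dimension $2$. Its determinant is thus $\mathrm{sgn}^{n_i}$. The central character of $\pi_i$ has order at most $2$ and level one, so it is trivial. Hence $n_i$ is even.

It follows that, in all cases, each $\pi_i$ is either the trivial character or an element of $\Pi_{G_i}(w^{(i)})$, for a group $G_i$ in our table and a weight $w^{(i)}$ with $W(w^{(i)})=W_i$. If $s\ge2$, then $\prod_iG_i$ is a proper reductive subgroup of $G$ of maximal rank, and so $\sum_id(G_i)\le d-1$. By Theorems~\ref{thm:trace} and~\ref{thm:classification}~(iii), there are $O(k^{d-1})$ parameters with $s\ge2$. Theorem~\ref{thm:classification}~(ii) now gives
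$$ck^d\le C_G\,\#\Pi_G(w)+O(k^{d-1}).$$
So $\Pi_G(w)$ is non-empty for all large $k$.
\end{proof}

\section{\bf Galois representations of conductor one}\label{sec:systems}

From now on, we assume that $m\ge7$ when $G$ is orthogonal, so that $G^{\ad}=\CG^{\ad}$ is simple. We write $\Gamma=\Gal(\Qbar/\Q)$. We let $\chi$ be the $p$-adic cyclotomic character, with Hodge--Tate weight $1$, and $\Frob_\ell$ an arithmetic Frobenius at $\ell$. All representations of $\Gamma$ are continuous.

\subsection{Definition and properties}
Let $H$ be a linear algebraic group over $\Qbar_p$. We say that $\rho:\Gamma\to H(\Qbar_p)$ has {\it conductor one} if it is unramified at all primes $\ell\ne p$, and $\xi\circ\rho$ is crystalline at $p$ for one faithful algebraic representation $\xi$ of $H$, hence for all algebraic representations.

When $H$ is connected and reductive, there is a unique conjugacy class of cocharacters $\mu$ of $H$ such that, for every $\xi$, the weights of $\xi\circ\mu$ are the Hodge--Tate weights of $\xi\circ\rho$ (see~\cite{ser79}). We call it the {\it Hodge--Tate cocharacter} of $\rho$. Since our base field is $\Q$, applying an element of $\Gal(\Qbar_p/\Q_p)$ to the coefficients of a representation preserves both its Hodge--Tate weights and the property of having conductor one.

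\begin{lem}\label{lem:cond-one}
We have the following:
\begin{enumerate}[(i)]
\item Every character of conductor one is an integral power of $\chi$.
\item If $\rho$ has conductor one, then the Zariski closure of $\rho(\Gamma)$ is connected.
\item Let $\rho,\rho':\Gamma\to\CG(\Qbar_p)$ have conductor one. If they have the same projection to $\CG^{\ad}$, and $\nu\circ\rho=\nu\circ\rho'$, then $\rho=\rho'$.
\end{enumerate}
\end{lem}

\begin{proof}
A crystalline character of $\Gal(\Qbar_p/\Q_p)$ is an unramified twist of a power of $\chi$, and a crystalline representation with finite image is unramified. Since $\Q$ has no non-trivial extension unramified at all finite primes, this gives (i). It also shows that a homomorphism of conductor one to a finite group is trivial. Applying this to the component group, we get (ii).

For (iii), the pair $(\rho,\rho')$ is a homomorphism of conductor one to the fibre product of $\CG$ with itself over $\CG^{\ad}\times\Gm$. On that group, $(g,g')\mapsto g'g^{-1}$ is an algebraic homomorphism to the centre of $\CG^{\der}$, which is finite. So $\rho'\rho^{-1}$ is trivial.
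\end{proof}

\subsection{The compatible system}\label{subsec:system}
We fix an even generic weight $w$, and $\pi\in\Pi_G(w)$. A twist of $\pi$ by a power of $|\det|$ is regular algebraic and essentially self-dual. The next theorem collects what we need about its Galois representations.

\begin{thm}\label{thm:system}
There are a number field $E$ and semisimple representations $r_\lambda:\Gamma\to\GL_m(E_\lambda)$, for all primes $p$ and all places $\lambda\mid p$ of $E$, with the following properties.
\begin{enumerate}[(i)]
\item The representation $r_\lambda$ has conductor one, with Hodge--Tate weights $W(w)+\epsilon$.
\item For $\ell\neq p$, the characteristic polynomial of $r_\lambda(\Frob_\ell)$ has coefficients in $E$ and is independent of $\lambda$. All its complex roots have absolute value $\ell^{\epsilon}$.
\item We have $r_\lambda\simeq r_\lambda^\vee\otimes\chi^{2\epsilon}$. If an irreducible constituent $s$ of $r_\lambda\otimes\Qbar_p$ satisfies $s\simeq s^\vee\otimes\chi^{2\epsilon}$, then the resulting pairing is alternating when $\epsilon=\frac12$, and symmetric when $\epsilon=0$.
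\item There is a place $\lambda$ for which $r_\lambda$ is absolutely irreducible.
\item For almost all $p$, all $\lambda\mid p$ and all irreducible constituents $s$ of $r_\lambda\otimes\Qbar_p$, the reduction $\bar s$ is irreducible on $\Gal(\Qbar/\Q(\zeta_p))$.
\end{enumerate}
\end{thm}

\begin{proof}
For the existence of the system, and for (i) and (ii), see~\cite[Theorem 2.1.1]{blggt}, \cite{car12} and the references given there. It can be realised over the fields $E_\lambda$ after enlarging $E$, by~\cite[Lemma 5.3.1]{blggt}. Part (iii) is~\cite[Corollary 1.3]{bc11}, part (iv) follows from~\cite[Theorem 1.7]{pt15}, and part (v) is~\cite[Proposition 5.3.2]{blggt}.
\end{proof}

We also need the following special case of~\cite[Theorem 5.5.1 and Lemma 1.4.3]{blggt}.

\begin{thm}[Barnet-Lamb--Gee--Geraghty--Taylor]\label{thm:blggt}
Let $s:\Gamma\to\GL_h(\Qbar_p)$ have conductor one, with $p\ge2(h+1)$. Assume that:
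\begin{enumerate}[(i)]
\item $s$ is symplectic with odd multiplier, or orthogonal with even multiplier;
\item its Hodge--Tate weights are distinct and lie in an interval of length $p-2$;
\item $\bar s$ is irreducible on $\Gal(\Qbar/\Q(\zeta_p))$.
\end{enumerate}
Then $s$ belongs to a compatible system of $h$-dimensional representations of $\Gamma$, indexed by the finite places of a number field.
\end{thm}

\subsection{The monodromy group}

\begin{prop}\label{prop:irreducible}
For almost all $p$ and all $\lambda\mid p$, the representation $r_\lambda$ is absolutely irreducible.
\end{prop}

\begin{proof}
Let $p>2(m+w_1+1)$ be a prime as in Theorem~\ref{thm:system}~(v), and let $s$ be an irreducible constituent of $r_\lambda\otimes\Qbar_p$. Its Hodge--Tate weights are $W'+\epsilon$ for some subset $W'\subset W(w)$. By Lemma~\ref{lem:cond-one}~(i), we have $\det s=\chi^b$, where
$$b=\epsilon\dim s+\sum_{x\in W'}x.$$
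On the other hand, Theorem~\ref{thm:system}~(ii) gives $b=\epsilon\dim s$. So the elements of $W'$ have sum zero, and (G1) implies that $W'=-W'$.

Therefore $s^\vee\otimes\chi^{2\epsilon}$ is a constituent of $r_\lambda\otimes\Qbar_p$ with the same Hodge--Tate weights as $s$. The weights of $r_\lambda$ are distinct, so these two constituents are isomorphic. By Theorem~\ref{thm:system}~(iii), $s$ is either symplectic with multiplier $\chi$, or orthogonal with trivial multiplier. Thus Theorem~\ref{thm:blggt} applies to $s$.

So every constituent belongs to a compatible system. By the Chebotarev and Brauer--Nesbitt theorems, the system $(r_\lambda)$ is the direct sum of these systems, after an extension of coefficients. By Theorem~\ref{thm:system}~(iv), there is only one summand.
\end{proof}

For such a prime $p$, Theorem~\ref{thm:system}~(iii) and Lemma~\ref{lem:cond-one}~(ii) allow us to conjugate $r_\lambda$ into $\GSp_m(\Qbar_p)$ or $\SO_m(\Qbar_p)$. We let $r_\lambda^{\ad}:\Gamma\to G^{\ad}(\Qbar_p)$ be its projection. The Hodge--Tate cocharacter of $r_\lambda^{\ad}$ is $w$, up to the sign of $w_n$ in type $D_n$. After conjugating by an element of the full orthogonal group, we may assume that it is $w$.

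\begin{prop}\label{prop:dense}
For $p$ and $\lambda$ as in Proposition~\ref{prop:irreducible}, the image of $r_\lambda^{\ad}$ is Zariski dense in $G^{\ad}$.
\end{prop}

\begin{proof}
Let $M$ be the Zariski closure of $r_\lambda(\Gamma)$ over $\Qbar_p$. It is connected by Lemma~\ref{lem:cond-one}~(ii), and it acts irreducibly. So it is reductive, its centre consists of scalars, and $M^{\der}\subset G$ acts irreducibly.

The derivative of the Hodge--Tate cocharacter is an element of the Lie algebra of $M$ with eigenvalues $W(w)+\epsilon$. Its traceless part has eigenvalues $W(w)$, and lies in the Lie algebra of $M^{\der}$. By (G2), the group $M^{\der}$ has rank $n$.

By Borel--de Siebenthal~\cite{bds49}, a proper connected reductive subgroup of $G$ of rank $n$ is contained in a subgroup of the form $\GL_n$, $\Sp_{h}\times\Sp_{m-h}$ or $\SO_h\times\SO_{m-h}$, with $0<h<m$. All of these act reducibly. Hence $M^{\der}=G$.
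\end{proof}

\subsection{Lifting to the similitude group}

\begin{prop}\label{prop:lift}
For $p$ and $\lambda$ as in Proposition~\ref{prop:irreducible}, $r_\lambda^{\ad}$ has a lift $\rho:\Gamma\to\CG(\Qbar_p)$ of conductor one such that $\nu\circ\rho=\chi^a$.
\end{prop}

\begin{proof}
In the symplectic case, we take $\rho=r_\lambda$. In the orthogonal case, the kernel of $\GSpin_m\to\SO_m$ is a central $\Gm$, on which $\nu$ is the squaring map. We use two facts about surjections of linear algebraic groups over $\Qbar_p$ whose kernel is a central torus. First, a representation of $\Gamma$ ramified at finitely many primes has a lift ramified at finitely many primes. Second, a crystalline representation of $\Gal(\Qbar_p/\Q_p)$ has a crystalline lift. These are due to Tate, Wintenberger and Conrad (see~\cite[\S\S5 and 6]{con11} and~\cite{pat19}).

Let $\rho_0:\Gamma\to\GSpin_m(\Qbar_p)$ be such a lift of $r_\lambda$. For each prime $\ell$, we choose a lift of the restriction of $r_\lambda$ to a decomposition group at $\ell$, which is unramified if $\ell\ne p$ and crystalline if $\ell=p$. It differs from the restriction of $\rho_0$ by a character $\eta_\ell$, and all but finitely many $\eta_\ell$ are unramified. By the Kronecker--Weber theorem, there is a character of $\Gamma$ which agrees with $\eta_\ell$ on inertia for every $\ell$. Twisting $\rho_0$ accordingly, we get a lift $\rho_1$ of conductor one.

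By Lemma~\ref{lem:cond-one}~(i), we have $\nu\circ\rho_1=\chi^b$ for some integer $b$. The Hodge--Tate cocharacter of $\rho_1$ lifts $w$, and its composition with $\nu$ has weight $b$. So $b$ is even if and only if $w$ lifts to $\Spin_m$, which happens if and only if $\sum_iw_i$ is even. Since $w$ is an even weight, we have
$$\sum_iw_i\equiv\sum_i\delta_i=\begin{cases}n(n+1)/2&\text{if } m=2n+1,\\ n(n-1)/2&\text{if } m=2n,\end{cases}\pmod 2.$$
Recalling that $n$ is even when $m=2n$, we see that this is even exactly when $m\equiv0,\pm1\bmod8$. Hence $b\equiv a\bmod2$, and we take $\rho=\rho_1\chi^{(a-b)/2}$.
\end{proof}

\section{\bf The number fields ramified at one prime}\label{sec:fields}

\subsection{Larsen's theorem}
For a connected reductive group $H$, we let $H^{\simc}$ be the simply connected cover of $H^{\ad}$.

\begin{thm}[{Larsen~\cite[Theorem 3.17]{lar95}}]\label{thm:larsen}
Let $R_p:\Gamma\to\GL_h(\Q_p)$ be a compatible system of semisimple representations with rational Frobenius polynomials. Assume that the Zariski closure $\mathbf{M}_p$ of $R_p(\Gamma)$ is connected for all $p$. Then, for almost all $p$, the group $\mathbf{M}_p^{\simc}$ is quasi-split and splits over an unramified extension of $\Q_p$. Moreover, the preimage in $\mathbf{M}_p^{\simc}(\Q_p)$ of the image of $\Gamma$ in $\mathbf{M}_p^{\ad}(\Q_p)$ is a hyperspecial maximal compact subgroup.
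\end{thm}

\subsection{The $p$-adic images}
We prove Theorems~B and~C together, the former being the case $t=1$.

\begin{proof}[Proof of Theorems~B and~C]
Let $G_i$ be the classical group which corresponds to $\CG_i$. By Proposition~\ref{prop:existence}, we can choose even generic weights $w^{(i)}$ and forms $\pi_i\in\Pi_{G_i}(w^{(i)})$. Let $h_i$ be the value of the highest root of $G_i$ on $w^{(i)}$. Since there are infinitely many choices for each weight, we may assume that the $h_i$ are distinct. Let $(r_{i,\lambda})$ be the compatible system attached to $\pi_i$, taken over a common coefficient field $E$. We set
$$R_p=\bigoplus_{i=1}^t\bigoplus_{\lambda\mid p}r_{i,\lambda},$$
viewed as a representation over $\Q_p$. These form a compatible system with rational Frobenius polynomials. The groups $\mathbf{M}_p$ are reductive, and they are connected by Lemma~\ref{lem:cond-one}~(ii).

Almost all primes $p\ge5$ satisfy the conclusion of Theorem~\ref{thm:larsen}, and that of Proposition~\ref{prop:irreducible} for every $\pi_i$. We fix such a prime, and a place $\lambda\mid p$.

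\medskip
{\it Step 1: the simple factors.} The group $\mathbf{M}_p^{\ad}$ is a product of $\Q_p$-simple groups, each of the form $\Res_{K/\Q_p}H$ with $H$ adjoint and absolutely simple. By Proposition~\ref{prop:dense}, $r_{i,\lambda}^{\ad}$ identifies $G_i^{\ad}$ with one of the simple factors of $\mathbf{M}_p^{\ad}$ over $\Qbar_p$. So there are a factor $\Res_{K_i/\Q_p}H_i$, an embedding $K_i\subset\Qbar_p$, and an isomorphism $H_i\otimes\Qbar_p\simeq G_i^{\ad}$ under which the projection
$$\theta_i:\Gamma\to H_i(K_i)$$
becomes $r_{i,\lambda}^{\ad}$. The largest Hodge--Tate weight of $\Gamma$ acting on the Lie algebra of $\Res_{K_i/\Q_p}H_i$ is $h_i$. So these $t$ factors are distinct.

By Theorem~\ref{thm:larsen}, each $K_i$ is unramified over $\Q_p$, and each $H_i$ is quasi-split. Furthermore, there are hyperspecial subgroups $U_i\subset H_i^{\simc}(K_i)$ such that the image of $(\theta_1,\ldots,\theta_t)$ contains that of $\prod_iU_i$.

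\medskip
{\it Step 2: the group $H_i$ is split.} Let $\sigma\in\Gal(\Qbar_p/K_i)$, and let $\xi$ be an algebraic representation of $H_i\otimes\Qbar_p$. Since $\theta_i$ takes values in $H_i(K_i)$, the representation ${}^\sigma\xi\circ\theta_i$ is obtained from $\xi\circ\theta_i$ by applying $\sigma$ to the coefficients. So they have the same Hodge--Tate weights. It follows that $\sigma$ fixes the conjugacy class of the Hodge--Tate cocharacter $w^{(i)}$. By Lemma~\ref{lem:diagram}, $\sigma$ acts trivially on the Dynkin diagram. As $H_i$ is quasi-split, it is split.

The diagram automorphisms of $\CG_i^{\ad}$ are defined over $\Z$, and $\CG_i^{\ad}(K_i)$ acts transitively on the hyperspecial subgroups of $\CG_i^{\der}(K_i)$. So we can identify $H_i$ with $\CG_i^{\ad}$ over $K_i$ in such a way that $U_i=\CG_i^{\der}(\CO_{K_i})$, and that $\theta_i$ is conjugate to $r_{i,\lambda}^{\ad}$ under $\CG_i^{\ad}(\Qbar_p)$.

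The preimage of $\theta_i(\Gamma)$ in $\CG_i^{\der}(K_i)$ is compact and contains $U_i$, so it is equal to $U_i$. Hence $\theta_i(\Gamma)$ normalises $U_i$. It therefore fixes the corresponding vertex of the Bruhat--Tits building, which means that $\theta_i(\Gamma)\subset\CG_i^{\ad}(\CO_{K_i})$.

\medskip
{\it Step 3: descent of the lift.} By Proposition~\ref{prop:lift}, $\theta_i$ has a lift $\rho_i:\Gamma\to\CG_i(\Qbar_p)$ of conductor one with $\nu\circ\rho_i=\chi^{a_i}$, where $a_i\in\{0,1\}$ is the integer attached to $\CG_i$. For $\sigma\in\Gal(\Qbar_p/K_i)$, the homomorphism $\sigma\circ\rho_i$ is another such lift. By Lemma~\ref{lem:cond-one}~(iii), we have $\sigma\circ\rho_i=\rho_i$. So $\rho_i$ takes values in $\CG_i(K_i)$. The morphism $\CG_i\to\CG_i^{\ad}\times\Gm$ is finite, and $(\theta_i,\chi^{a_i})$ takes integral values. Hence $\rho_i(\Gamma)\subset\CG_i(\CO_{K_i})$.

\medskip
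{\it Step 4: the image.} Let $\Delta$ be the image of $(\rho_1,\ldots,\rho_t)$, and $U=\prod_iU_i$. By Step 1, for $g,g'\in U$, there are central elements $z,z'$ such that $zg$ and $z'g'$ lie in $\Delta$. So $\Delta$ contains the commutator of $g$ and $g'$. The group $U$ is generated by its root subgroups, and since $p\ge5$, each root element is a commutator of a root element with an element of the maximal torus. Therefore $U\subset\Delta$, which proves Theorem~C.

In particular, $\rho_i(\Gamma)$ contains the kernel $\CG_i^{\der}(\CO_{K_i})$ of $\nu$ on $\CG_i(\CO_{K_i})$. Its image under $\nu$ is $\chi^{a_i}(\Gamma)$, which is trivial if $a_i=0$ and equal to $\Z_p^\times$ if $a_i=1$. This gives the image stated in Theorem~B.

Finally, suppose that $p$ splits completely in $E$. Then $r_{i,\lambda}$ is defined over $\Q_p$. The adjoint group of its Zariski closure is therefore an absolutely simple quotient of $\mathbf{M}_p$ defined over $\Q_p$, and so $K_i=\Q_p$. These primes have positive density.
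\end{proof}

\subsection{The finite Galois groups}

\begin{proof}[Proof of Theorem~A]
We apply Theorem~B to $\CG=\GSpin_m$, for which $a=0$. Let $\F_q$ be the residue field of $K$. Since $\Spin_m$ is smooth, the reduction map $\Spin_m(\CO_K)\to\Spin_m(\F_q)$ is surjective. We let $N$ be the field cut out by the reduction of $\rho$. The subfield fixed by the centre of $\Spin_m(\F_q)$ has Galois group $\Omega_m(q)$ or $\mathrm{P}\Omega_m^+(q)$.
\end{proof}

\begin{rem}\rm
When $a=1$, the reduction of $\rho$ has image $\{g\in\CG(\F_q):\nu(g)\in\F_p^\times\}$. This group contains $\F_p^\times\cdot\CG^{\der}(\F_q)$ with index $2$. So its projection to $\CG^{\ad}(\F_q)$ contains the finite simple group of type $G$ over $\F_q$ with index at most $2$. For $\CG=\GSp_{2n}$, this projection is $\PSp_{2n}(\F_q)$ if $[\F_q:\F_p]$ is even, and $\PGSp_{2n}(\F_q)$ if it is odd.
\end{rem}

\begin{rem}\rm
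A set of primes of density zero is discarded in exactly two places, namely Theorem~\ref{thm:system}~(v) and Theorem~\ref{thm:larsen}. If both statements held with finitely many exceptions for one form $\pi\in\Pi_G(w)$ of even generic weight, then the proof above would give Theorem~B for all large $p$. We do not know how to prove this.
\end{rem}

\end{document}
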